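# A proof of the Füredi–Kahn–Seymour conjecture on hypergraph matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fractional matching $x$ of a hypergraph there is a random matching containing each edge $e$ with probability $x_e/(|e|-1+1/|e|)$. This settles a 1993 conjecture of Füredi, Kahn and Seymour. The bound is attained by projective planes. The distribution can be computed in polynomial time, as conjectured by Brubach, Sankararaman, Srinivasan and Xu, and the theorem extends to $b$-matchings. As a consequence we obtain sharp lower bounds on the matching number of a hypergraph in terms of its degrees and edge sizes.

## 1. Introduction

How large a matching is forced by upper bounds on the degrees? Henning and Yeo [HY] found all lower bounds, linear in the order and size, on the matching number of connected graphs of given maximum degree. Haxell and Scott [HS] did the same for subcubic graphs in terms of the number of vertices of each degree. These results rest on the Tutte–Berge formula and the Gallai–Edmonds theorem, which are not available for hypergraphs. For hypergraphs, a sharp answer allowing arbitrary edge sizes, multiplicities and weights was conjectured by Füredi, Kahn and Seymour [FKS].

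Throughout, a hypergraph $H=(V,E)$ is finite, its edges are nonempty, and parallel edges are allowed. A *matching* is a set of pairwise disjoint edges, and $\nu(H)$ is the largest size of a matching. A *fractional matching* is a vector $x\in\mathbb R_{\ge0}^E$ with $\sum_{e\ni v}x_e\le1$ for every vertex $v$. Put

$$h(k)=k-1+\frac1k,\qquad h_e=h(|e|).$$

**Conjecture** [FKS]. *For every hypergraph, every fractional matching $x$ and every $w\in\mathbb R_{\ge0}^E$, there is a matching $M$ with*

$$\sum_{e\in M}h_ew_e\ \ge\ \sum_{e\in E}w_ex_e. \tag{1}$$

Equality holds for a projective plane of order $k-1$ (a triangle if $k=2$) with $x\equiv1/k$ and $w\equiv1$.

### Previous results

Füredi [F] proved the unweighted uniform case. Füredi, Kahn and Seymour proved (1) when $H$ is uniform, when $H$ is intersecting, and when $w$ is constant. The uniform case was made algorithmic by Chan and Lau [CL] and extended to $b$-matchings by Parekh and Pritchard [PP]. Recent preprints carry the uniform bound over to edge colourings [QLS] and matchoids [CZ].

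For general weighted hypergraphs, (1) was known only with $h(k)$ replaced by a larger function:

| Source | Factor for edges of size $k$ |
|---|---|
| Brubach, Sankararaman, Srinivasan and Xu [BSSX] | $k+O(k\exp(-k))$ |
| Anegg, Angelidakis and Zenklusen [AAZ] | $k-(k-1)x_e$, which tends to $k$ as $x_e\to0$ |
| Bansal and Harris [BH] | $k-1/k+O(1/k^2)$ |

Bansal and Harris also proved the conjecture when all edges have size at most 3. It remained open even when all edges have size 3 or 4.

### New results

Call $p\in\mathbb R_{\ge0}^E$ *achievable* if there is a random matching $M$ with $\Pr(e\in M)=p_e$ for all $e$.

**Theorem 1.** *For every fractional matching $x$ of a hypergraph, the vector $(x_e/h_e)_{e\in E}$ is achievable. If $x$ is rational, a suitable distribution on matchings can be computed in deterministic polynomial time.*

Taking the expectation of $\sum_{e\in M}h_ew_e$ proves the Füredi–Kahn–Seymour conjecture. The second sentence proves the sampling conjecture of [BSSX] (see [AAZ, Conjecture 2]).

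The main step is a stronger statement for hypergraphs without small edges.

**Theorem 2.** *Suppose that every edge of $H$ has size at least 3, and let $x\in\mathbb R_{>0}^E$ be arbitrary. Put*

$$d_v=\sum_{e\ni v}x_e,\qquad D_e=\Big(\frac1{|e|}\sum_{v\in e}d_v^2\Big)^{1/2}.$$

*Then the vector $\big(x_e/(h_eD_e)\big)_{e\in E}$ is achievable.*

The quadratic mean cannot be replaced by the arithmetic mean. For many $k$-edges that share one vertex and are otherwise disjoint, the probabilities would then sum to nearly $k/h(k)>1$.

Given positive integers $(b_v)_{v\in V}$, a *$b$-matching* is a set of edges covering each vertex $v$ at most $b_v$ times. For non-uniform $b$-matchings, the factor $k-(k-1)x_e$ was obtained in [AAZ]. We obtain the factor $h(k)$.

**Theorem 3.** *Let $x\in[0,1]^E$ satisfy $\sum_{e\ni v}x_e\le b_v$ for all $v$. Then there is a random $b$-matching containing each edge $e$ with probability $x_e/h_e$. For rational $x$, such a distribution can be computed in polynomial time.*

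For the question we began with, we obtain the following bounds.

**Corollary 4.** *Let $H$ be a hypergraph, and put $\Delta_e=\max_{v\in e}\deg v$.*

(a) *We have $\nu(H)\ge\sum_e 1/(h_e\Delta_e)$. If all edges have size at least 3, then $\Delta_e$ may be replaced by the quadratic mean of the degrees in $e$.*

(b) *If $H$ has maximum degree at most $\Delta$ and has $m_k$ edges of size $k$, then*

$$\nu(H)\ge\frac1\Delta\sum_k\frac{m_k}{k-1+1/k}.$$

(c) *If $H$ is $k$-uniform with $k\ge3$ and has $n_i$ vertices of degree $i$, then for every $s\ge0$,*

$$\nu(H)\ge\sum_i\frac{3si-(si)^3}{2(k^2-k+1)}\,n_i .$$

Suppose that $k$ divides $\Delta$ and that a projective plane of order $k-1$ exists. Taking each line $\Delta/k$ times gives equality in all three parts, with $s=1/\Delta$ in (c). Disjoint unions of such planes of different orders give equality in (a) and (b). For connected simple graphs, the specialised bounds of [HY] are of course stronger.

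### Method

The proofs in [CL, BH] use the sparsity of extreme fractional matchings. Our proof of Theorem 2 instead maximises a concave cubic potential. At the maximum, we find an edge whose weight pays for the loss in potential caused by deleting all edges that meet it.

Finding such an edge by averaging is in the spirit of Shearer's argument for independent sets [S] and its weighted form due to Martinsson and Steiner [MS]. The potential is a cubic relative of the Motzkin–Straus quadratic form [MoS].

Edges of size 2 need a separate argument. It uses the surplus that Theorem 2 gives to a triple when some of its vertices are partly occupied by such edges.

We use two standard facts about achievable vectors. First, if $p$ is achievable and $0\le p'\le p$, then $p'$ is achievable, by discarding edges at random. Second, by the separating hyperplane theorem, $p\ge0$ is achievable if and only if for every $c\in\mathbb R^E_{\ge0}$ some matching $M$ satisfies $c(M)\ge c\cdot p$. Here $c(M)=\sum_{e\in M}c_e$.

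## 2. Three elementary inequalities

For $k\ge3$ and $s,\rho\in[0,1]$, define

$$\omega_k=\frac{k}{k-1},\qquad \beta(\rho)=\frac{\rho^2(3-\rho)}2,\qquad \varphi(s)=\frac{s}{\max\{1-s,\ 1/2\}}.$$

Thus $\varphi(s)=s/(1-s)$ on $[0,\frac12]$, and $\varphi(s)=2s$ on $[\frac12,1]$.

**Lemma 5.** *Let $k\ge3$, and let $\rho,s_1,\dots,s_k\in[0,1]$ satisfy $\rho\le\sum_i s_i$. Then*

$$\omega_k\,\beta(\rho)\le\sum_{i=1}^k\varphi(s_i).$$

*Proof.* Let $s_0=\rho/k\le1/3$. The tangent to the convex function $s/(1-s)$ at $s_0$ is

$$\lambda(s)=\frac{s-s_0^2}{(1-s_0)^2}.$$

Hence $\lambda\le\varphi$ on $[0,\frac12]$. Also $\lambda(1)=(1+s_0)/(1-s_0)\le2=\varphi(1)$. Both functions are affine on $[\frac12,1]$, so $\lambda\le\varphi$ on all of $[0,1]$. As $\lambda$ is affine and increasing,

$$\sum_i\varphi(s_i)\ge k\lambda(s_0)=\frac{k\rho}{k-\rho}.$$

It remains to show that $\beta(\rho)\frac{k-\rho}{k-1}\le\rho$. Since $k\ge3$, we have $\frac{k-\rho}{k-1}\le\frac{3-\rho}2$. Therefore

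$$\beta(\rho)\,\frac{k-\rho}{k-1}\le\rho\cdot\frac{\rho(3-\rho)^2}{4}\le\rho,$$

because $4-\rho(3-\rho)^2=(1-\rho)^2(4-\rho)\ge0$. ∎

**Lemma 6.** *If $a,b>0$ and $0\le s\le\min\{a,b\}$, then*

$$(a-s)\,b^3\varphi(s/b)+(b-s)\,a^3\varphi(s/a)\le s\,(a^2b+ab^2).$$

*Proof.* Assume $a\ge b$. The left side is $sG(s)$, where

$$G(s)=\frac{b^2(a-s)}{\max\{1-s/b,\ 1/2\}}+\frac{a^2(b-s)}{\max\{1-s/a,\ 1/2\}}.$$

The second term is continuous. It equals $a^3(b-s)/(a-s)$ for $s\le a/2$ and $2a^2(b-s)$ for $s\ge a/2$, so it is nonincreasing on $[0,b]$. On $[b/2,b]$ the first term equals $2b^2(a-s)$. So $G$ is nonincreasing on $[b/2,b]$, and it suffices to prove $G(s)\le a^2b+ab^2$ for $s\le b/2$. In that range,

$$G(s)=\frac{b^3(a-s)}{b-s}+\frac{a^3(b-s)}{a-s}=ab^2+a^2b-s(a-b)\Big(\frac{a^2}{a-s}-\frac{b^2}{b-s}\Big).$$

The last bracket is nonnegative, because $y\mapsto y^2/(y-s)$ is nondecreasing for positive $y\ge2s$. ∎

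**Lemma 7.** *Let $k\ge3$ and $t_1,\dots,t_k>0$, and put $T=(\frac1k\sum_i t_i^2)^{1/2}$. Then*

$$\omega_k\sum_i t_i^3+\sum_{i\ne j}t_i^2t_j\le\omega_k\,(k^2-k+1)\,T^3,$$

*where the second sum is over ordered pairs.*

*Proof.* By homogeneity assume $T=1$. Then $\sum_{i\ne j}t_i^2t_j=k\sum_i t_i-\sum_i t_i^3$. Put $K=k(k-1)$. After multiplication by $k-1$, the claim reads

$$\sum_i(t_i^3+Kt_i)\le k(K+1).$$

Let $\alpha=(K-1)/2$. Since $k\ge3$, we have $t_i\le\sqrt k\le\alpha$. Hence

$$0\le(t_i-1)^2(\alpha-t_i)=\alpha+(\alpha+2)t_i^2-Kt_i-t_i^3.$$

Summing over $i$ gives $\sum_i(t_i^3+Kt_i)\le k(2\alpha+2)=k(K+1)$. ∎

## 3. Edges of size at least three

In this section every edge has size at least 3. For $z\in\mathbb R^E_{\ge0}$ write

$$t_v=\sum_{f\ni v}z_f,\qquad T_e=\Big(\frac1{|e|}\sum_{v\in e}t_v^2\Big)^{1/2},\qquad \ell_v(e)=\sum_{f\ni v,\ f\cap e\ne\emptyset}z_f .$$

We call $t_v$ the *load* at $v$. Then $\ell_v(e)$ is the load lost at $v$ when all edges meeting $e$, including $e$ itself, are deleted. Define

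$$L(e)=\frac12\sum_{v\in V}\big(3t_v\,\ell_v(e)^2-\ell_v(e)^3\big).$$

**Lemma 8.** *If $z\neq0$, then some edge $e$ with $z_e>0$ satisfies $L(e)\le|e|\,h_e\,T_e^3$.*

*Proof.* Discard all edges with $z_e=0$ and all vertices with $t_v=0$. Then

$$L(e)=\sum_v t_v^3\,\beta\big(\ell_v(e)/t_v\big).$$

For distinct vertices $u,v$, let $t_{uv}=\sum_{f\supseteq\{u,v\}}z_f$. Note that $t_{uv}\le\min\{t_u,t_v\}$.

If $v\in e$, then $\ell_v(e)=t_v$, and $\beta(1)=1$. If $v\notin e$, then $\ell_v(e)\le\sum_{u\in e}t_{uv}$, so Lemma 5 applies with $\rho=\ell_v(e)/t_v$ and the numbers $t_{uv}/t_v$ for $u\in e$. This gives

$$\omega_{|e|}L(e)\le\omega_{|e|}\sum_{v\in e}t_v^3+\sum_{u\in e}\sum_{v\notin e}t_v^3\,\varphi(t_{uv}/t_v). \tag{2}$$

Multiply (2) by $z_e$ and sum over $e$. The edges containing $u$ but not $v$ have total $z$-weight $t_u-t_{uv}$. So, with all sums over ordered pairs, the last term of (2) contributes

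$$\sum_{u\ne v}(t_u-t_{uv})\,t_v^3\,\varphi(t_{uv}/t_v)\ \le\ \sum_{u\ne v}t_{uv}\,t_u^2t_v\ =\ \sum_e z_e\sum_{\substack{u,v\in e\\u\ne v}}t_u^2t_v .$$

The inequality is Lemma 6, applied to the terms $(u,v)$ and $(v,u)$ together. Now apply Lemma 7 to each edge, noting that $k^2-k+1=k\,h(k)$:

$$\sum_e z_e\,\omega_{|e|}L(e)\le\sum_e z_e\Big(\omega_{|e|}\sum_{v\in e}t_v^3+\sum_{\substack{u,v\in e\\u\ne v}}t_u^2t_v\Big)\le\sum_e z_e\,\omega_{|e|}\,|e|\,h_eT_e^3 .$$

The weights $z_e\omega_{|e|}$ are positive, so some edge satisfies the claim. ∎

Fix $c\in\mathbb R^E_{\ge0}$, and define $\mu_e\ge0$ by $c_e=|e|\,h_e\,\mu_e^3$. Our potential is

$$F(z)=\frac32\sum_e|e|\,\mu_e^2\,z_e-\frac12\sum_v t_v^3 .$$

For $S\subseteq E$, let $\Phi(S)$ be the maximum of $F(z)$ over all $z\ge0$ supported on $S$. The maximum exists because $F(z)\to-\infty$ as $\max_e z_e\to\infty$. Clearly $\Phi(S)\ge0$ and $\Phi(\emptyset)=0$. For $e\in S$, let

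$$S_e=\{f\in S: f\cap e=\emptyset\}.$$

**Proposition 9.** *Every nonempty $S\subseteq E$ contains an edge $e$ with*

$$\Phi(S)\le c_e+\Phi(S_e). \tag{3}$$

*Consequently, some matching $M$ satisfies $c(M)\ge\Phi(E)$.*

*Proof.* If $\Phi(S)=0$, any edge of $S$ will do. Otherwise let $z\ne0$ attain $\Phi(S)$. For every $f$ with $z_f>0$ we have $\partial F/\partial z_f=0$. This says that

$$|f|\,\mu_f^2=\sum_{v\in f}t_v^2,\qquad\text{that is,}\qquad\mu_f=T_f. \tag{4}$$

Let $e$ be the edge given by Lemma 8. By (4), $L(e)\le c_e$.

Obtain $z'$ from $z$ by setting $z'_f=0$ for every edge $f$ that meets $e$. Then $z'$ is supported on $S_e$, and its load at $v$ is $t_v-\ell_v(e)$. Using (4) again,

$$F(z)-F(z')=\frac32\sum_v t_v^2\,\ell_v(e)-\frac12\sum_v\Big(t_v^3-\big(t_v-\ell_v(e)\big)^3\Big)=L(e)\le c_e .$$

This proves (3).

Now start with $S=E$, and repeatedly choose such an edge $e$ and replace $S$ by $S_e$, until $S$ is empty. The chosen edges form a matching $M$ with $c(M)\ge\Phi(E)$. ∎

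**Proof of Theorem 2.** Let $p_e=x_e/(h_eD_e)$ and fix $c\ge0$. By Proposition 9, it suffices to show that

$$\Phi(E)\ge c\cdot p. \tag{5}$$

Take $z_e=x_e\mu_e/D_e$. Then

$$\sum_e|e|\,\mu_e^2z_e=\sum_e\frac{|e|\,\mu_e^3\,x_e}{D_e}=c\cdot p .$$

By convexity of the cube, $t_v^3\le d_v^2\sum_{e\ni v}x_e(\mu_e/D_e)^3$ for each vertex $v$. Summing over $v$ and using $\sum_{v\in e}d_v^2=|e|D_e^2$ gives

$$\sum_v t_v^3\le\sum_e x_e\,\frac{\mu_e^3}{D_e^3}\,|e|D_e^2=c\cdot p .$$

Hence $F(z)\ge\frac32\,c\cdot p-\frac12\,c\cdot p=c\cdot p$, which proves (5). ∎

## 4. Arbitrary edge sizes

We now prove the existence statement of Theorem 1. Let $x$ be a fractional matching. We may assume $x_e>0$ for all $e$. Call an edge *large* if it has size at least 3. Let $E_2$ be the set of edges of size 2, and put

$$\tau_v=\sum_{e\in E_2,\ e\ni v}x_e\in[0,1].$$

The large edges at $v$ have total $x$-weight at most $1-\tau_v$.

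We first sample a matching $A\subseteq E_2$ of proposed edges. We then sample a matching $B$ of large edges from a distribution that depends on $A$. Finally we add to $B$ the proposed edges that it leaves free.

### Step 1: the proposed edges

Edmonds' theorem [E] states that a vector $y\ge0$ on the edges of a multigraph is achievable if and only if it is a fractional matching and

$$\sum_{e\subseteq U}y_e\le\frac{|U|-1}2$$

for every vertex set $U$ of odd size at least 3.

For $e=uv\in E_2$, put

$$N_e=\max\Big\{\tau_u,\ \tau_v,\ \tfrac34(\tau_u+\tau_v)\Big\},\qquad y_e=\frac{x_e}{N_e}.$$

Since $N_e\ge\tau_v$ for both ends $v$ of $e$, the vector $y$ is a fractional matching. Also

$$y_e\le\frac{4x_e}{3(\tau_u+\tau_v)}\le\frac{x_e}3\Big(\frac1{\tau_u}+\frac1{\tau_v}\Big).$$

So $\sum_{e\subseteq U}y_e\le|U|/3\le(|U|-1)/2$ whenever $|U|\ge3$. Hence there is a random matching $A\subseteq E_2$ with $\Pr(e\in A)=x_e/N_e$.

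### Step 2: a cap at each vertex

Call a vertex $u$ *protected* if $A$ contains an edge $uv$ with $\tau_v>3\tau_u$. In that case $\tau_u<1/3$ and $N_{uv}=\tau_v$, and we set

$$R_u=\frac{3-\tau_v}{6(1-\tau_u)}.$$

For every other vertex set $R_u=1/2$. In both cases $1/3\le R_u\le1/2$.

These caps satisfy

$$1-(1-\tau_u)R_u-(1-\tau_v)R_v=\tfrac23N_e\qquad\text{for every }e=uv\in A. \tag{6}$$

To see this, assume $\tau_u\le\tau_v$, so that $R_v=1/2$.

- If $\tau_v\le3\tau_u$, then $R_u=1/2$, and both sides of (6) equal $(\tau_u+\tau_v)/2$.
- If $\tau_v>3\tau_u$, the left side is $1-\frac{3-\tau_v}6-\frac{1-\tau_v}2=\frac23\tau_v=\frac23N_e$.

### Step 3: rates for the large edges

For $|f|\ge4$, let $r_f(A)=1/h_f$. This is at most $4/13$, which is less than $1/3$. For $|f|=3$, let

$$\sigma_f=\frac1{14}\sum_{u\in f}(2\tau_u-\tau_u^2),\qquad\delta_f=\min\Big\{\sigma_f,\frac1{14}\Big\},\qquad r_f(A)=\min\Big\{\frac37+\delta_f,\ \min_{u\in f}R_u\Big\}.$$

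In all cases,

$$r_f(A)\le R_u\qquad\text{for every }u\in f. \tag{7}$$

**Claim 1.** *For every outcome $A$, the vector $(x_f\,r_f(A))$ is achievable in the hypergraph of large edges.*

*Proof.* Apply Theorem 2 to the large edges with weights $x$. Then $d_v\le1-\tau_v$, so $D_f\le1$ for every large $f$. For a triple $f$ we have, more precisely,

$$0<D_f^2\le\frac13\sum_{u\in f}(1-\tau_u)^2=1-\frac{14}3\sigma_f .$$

Since $(1-s)^{-1/2}\ge1+s/2$ for $0\le s<1$, it follows that

$$\frac1{h_fD_f}\ge\frac37\Big(1+\frac73\sigma_f\Big)=\frac37+\sigma_f.$$

Thus $r_f(A)\le1/(h_fD_f)$ for every large $f$. ∎

**Claim 2.** *Every large edge $f$ satisfies $\mathbb E\,r_f(A)\ge1/h_f$.*

*Proof.* We may assume $|f|=3$. Write $\delta=\delta_f$ and $r=3/7+\delta$, so that $r\le1/2$. With $a_+=\max\{a,0\}$, we have

$$r_f(A)\ge r-\sum_{u\in f}(r-R_u)_+ .$$

So it suffices to show that

$$\sum_{u\in f}\mathbb E\,(r-R_u)_+\le\delta. \tag{8}$$

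If $u$ is not protected, then $(r-R_u)_+=0$. Suppose that $u$ is protected by the edge $e=uv$. Using $r-\frac1{2(1-\tau_u)}\le0$ and $\tau_v\le1$, we get

$$r-R_u=\Big(r-\frac1{2(1-\tau_u)}\Big)+\frac{\tau_v}{6(1-\tau_u)}\le\tau_v\Big(r-\frac1{3(1-\tau_u)}\Big)\le\tau_v\Big(r-\frac{1+\tau_u}3\Big).$$

This edge belongs to $A$ with probability $x_e/\tau_v$. Summing over all edges that can protect $u$ gives

$$\mathbb E\,(r-R_u)_+\le\tau_u\Big(r-\frac{1+\tau_u}3\Big)_+ . \tag{9}$$

If $\delta=1/14$, then $r=1/2$. The right side of (9) is then at most $\max_\tau\tau(\frac16-\frac\tau3)=\frac1{48}$, and (8) follows from $\frac3{48}<\frac1{14}$.

Otherwise $\delta=\sigma_f<1/14$. For every $\tau\in[0,1]$,

$$\tau\Big(r-\frac{1+\tau}3\Big)=\frac{2\tau-\tau^2}{21}+\Big(\delta\tau-\frac27\tau^2\Big)\le\frac{2\tau-\tau^2}{21}+\frac78\delta^2\le\frac{2\tau-\tau^2}{21}+\frac\delta{16}.$$

The last expression is nonnegative, so it also bounds the positive part in (9). The left side of (8) is therefore at most

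$$\frac23\sigma_f+\frac3{16}\delta=\frac{41}{48}\delta\le\delta. \qquad ∎$$

### Step 4: assembling the matching

Given $A$, use Claim 1 to sample a matching $B$ of large edges with $\Pr(f\in B\mid A)=x_f\,r_f(A)$. Let $M$ consist of $B$ together with those edges of $A$ that meet no edge of $B$. Then $M$ is a matching.

By Claim 2, $\Pr(f\in M)\ge x_f/h_f$ for every large edge $f$.

By (7), conditionally on $A$, a vertex $u$ is covered by $B$ with probability at most $(1-\tau_u)R_u$. The union bound and (6) now give, for every $e\in E_2$,

$$\Pr(e\in M)\ge\frac{x_e}{N_e}\cdot\frac23N_e=\frac{x_e}{h(2)}.$$

It remains to add the edges of size 1. First discard edges at random, so that each edge of size at least 2 appears with probability exactly $x_e/h_e\le x_e$. Then each vertex $v$ is uncovered with probability at least the total $x$-weight of the singleton edges at $v$. Whenever $v$ is uncovered and has singleton edges, add one of them, chosen with probability proportional to $x$. Each singleton edge $e$ now appears with probability at least $x_e=x_e/h(1)$.

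Hence $(x_e/h_e)$ is achievable. ∎

**Proof of Corollary 4.** The vector $x_e=1/\Delta_e$ is a fractional matching. Taking the expected size of the random matching in Theorem 1 gives the first statement of (a), and hence (b). The second statement of (a) follows in the same way from Theorem 2 with $x\equiv1$. For (c), apply Proposition 9 with $c\equiv k^2-k+1$, so that $\mu\equiv1$, and evaluate $F$ at $z\equiv s$. ∎

## 5. The algorithm

We now prove the algorithmic statement of Theorem 1. We use two standard consequences of the ellipsoid method.

**(I)** [GLS, §4.3] Suppose a concave function on $\mathbb R^n$ can be evaluated to any given precision in polynomial time. Then its maximum over a rational box can be computed to within $\varepsilon$ in time polynomial in the input size and $\log(1/\varepsilon)$.

**(II)** [AAZ, Appendix A], building on [CV]. Let $p\in[0,1]^E$ be rational. Suppose a polynomial-time algorithm finds, for each rational $c\in\mathbb R^E$, a matching $M$ with $c(M)\ge c\cdot p$. Then one can compute in polynomial time an explicit list of matchings with probabilities such that $\Pr(e\in M)\ge p_e$ for all $e$.

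In (II) it suffices to treat $c\ge0$: replace negative weights by zero and drop those edges from the output. The probabilities can also be made exactly $p_e$. For each edge in turn, remove it from enough of the listed matchings, splitting at most one entry of the list into two.

**Large edges.** In the setting of Theorem 2, let $p$ be rational with $0\le p_e\le x_e/(h_eD_e)$, and let $c\ge0$ be rational.

Writing $|t_v|^3$ in place of $t_v^3$ extends $F$ to a concave function on $\mathbb R^E$. By (4), every nonnegative maximiser satisfies $z_e\le\mu_e\le1+c_e$. So (I) computes any value $\Phi(S)$ to within $\varepsilon$.

Start with $S=E$. Repeatedly choose $e\in S$ maximising the computed value of $c_e+\Phi(S_e)$, and replace $S$ by $S_e$. By (3), each step loses at most $2\varepsilon$. By (5), the resulting matching satisfies

$$c(M)\ge c\cdot p-2|E|\varepsilon .$$

Let $Q$ be the product of the denominators of all entries of $c$ and $p$. Then $c(M)-c\cdot p$ is an integer multiple of $1/Q$. Taking $\varepsilon=1/(4|E|Q)$ therefore gives $c(M)\ge c\cdot p$ in polynomial time. By (II), we can compute a distribution with marginals $p$.

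**All edges.** In Section 4, the distribution of $A$ is computed by (II) together with Edmonds' maximum-weight matching algorithm. It has polynomially many outcomes. For each outcome, the vector $(x_f\,r_f(A))$ is rational, so the conditional distribution of $B$ is computed as above. The discarding of edges and the insertion of singletons in Step 4 can be carried out on the resulting list, splitting at most one entry per edge. This completes the proof of Theorem 1. ∎

## 6. Extension to $b$-matchings

**Proof of Theorem 3.** The admissible vectors $x$ form a polytope. Any rational point of it can be written in polynomial time as a convex combination of extreme points [GLS]. The conclusion is linear in $x$, so we may assume that $x$ is an extreme point. Let

$$I=\{e:x_e=1\},\qquad J=\{e:0<x_e<1\},\qquad b'_v=b_v-|\{e\in I:v\in e\}|.$$

The incidence vectors of the edges in $J$ are linearly independent, since otherwise $x$ could be perturbed in two opposite directions. So any $j$ edges of $J$ cover at least $j$ vertices. By Hall's theorem, there are distinct representatives $v(e)\in e$ for $e\in J$.

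At each vertex $v$, lay out the edges $e\in J$ containing $v$ as consecutive intervals $[a_{e,v},\,a_{e,v}+x_e)$ inside $[0,b'_v)$, starting at $0$. If $v=v(e)$ for some $e$, put that edge first.

We build a new hypergraph on the vertices $(v,j)$, where $j$ is an integer with $0\le j<b'_v$. For $e\in J$ and $s\in[0,x_e)$, put

$$e(s)=\{(v,\lfloor a_{e,v}+s\rfloor):v\in e\}.$$

As $s$ varies, each floor changes at most once, and the floor at $v(e)$ is always $0$. So $e(s)$ takes at most $|e|$ values, which we call the *pieces* of $e$. Each piece has size $|e|$ and contains $(v(e),0)$. The pieces of all edges of $J$ are the edges of the new hypergraph.

Give each piece a weight equal to the length of the set of $s$ producing it. The pieces of $e$ have total weight $x_e$. The total weight at $(v,j)$ is the length of a subset of $[j,j+1)$, so these weights form a fractional matching.

Apply Theorem 1 to this fractional matching. A matching contains at most one piece of $e$, since all pieces of $e$ share a vertex. So the random matching contains some piece of $e$ with probability exactly $x_e/h_e$.

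The edges of $J$ that have a chosen piece cover each vertex $v$ at most $b'_v$ times. Together with $I$ they form a $b$-matching. Finally, discard edges of $I$ so that each appears with probability $1/h_e$. All steps take polynomial time. ∎
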